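\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ul}{\underline{\lambda}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sign}{Sign}

\title{Seifert fibering operators for modular categories}
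\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Reshetikhin--Turaev invariants of Seifert fibrations of any modular
category have a canonical one-parameter deformation, given by a Verlinde formula with one
unitary matrix for each singular fiber. In Euler number zero, it computes the traces of
automorphisms of curves on the Hodge summands of conformal blocks. We deduce a fixed point
formula for equivariant signatures. We also show that such traces determine the $R$-matrix
of the associated cohomological field theory to all orders.
\end{abstract}

\maketitle

\section{Introduction}

This article studies how an automorphism of a curve acts on the Hodge decomposition of its
space of conformal blocks. We show that the answer is local at the branch points, for every
modular category. The local terms deform the matrices of the modular representation of
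$\mathrm{SL}_2(\Z)$.

\subsection{Seifert fibrations}\label{introseifert}

Let $\Cat$ be a modular fusion category over $\C$. Denote by $\Lambda$ its set of simple
objects, by $0$ the unit, by $\lambda\mapsto\lambda^\dagger$ the duality and by $S$ the
unitary $S$-matrix. Take a surface of genus $h$ with $r$ boundary components, multiply it by
a circle, and fill the boundary tori with slopes $x_1,\dots,x_r\in\Q$, where $0$ is the
trivial filling. The result is a Seifert fibration $M$ of Euler number $\pm\sum_ix_i$. Color
the $i$-th core by $\lambda_i\in\Lambda$. Up to a phase, the Reshetikhin--Turaev invariant is
\begin{equation}\label{RT}
 \tau(M)=\sum_{e\in\Lambda}S_{0e}^{\,2-2h-r}\prod_{i=1}^rW_{x_i}(\lambda_i,e),
\end{equation}
where $W_x$ is the matrix of an element of $\mathrm{SL}_2(\Z)$ in the modular
representation and $W_0=S$. See \cite{Han} and Section~\ref{subRT}.

Physics predicts that \eqref{RT} sometimes belongs to a family. Closset, Kim and Willett
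\cite{CKW} write the partition function of a supersymmetric gauge theory on $M$ as a sum of
the same shape. Its factors, the \emph{Seifert fibering operators}, depend on mass
parameters. Gang, Kim, Lee, Shim and Yamazaki \cite{GKLSY} propose that for superconformal
theories of rank zero, which have one such parameter, a special value gives the invariants of
a non-unitary modular category. Related deformations appear in \cite{GP,DGNPY}.

All of these start from a field theory and arrive at a category. We consider the converse
problem: does an arbitrary modular category come with such a deformation, and what does the
deformation compute? It cannot come from deforming $\Cat$, which is rigid by Ocneanu's
theorem.

\subsection{Hodge structures}

To a smooth curve $X$ with colored marked points, $\Cat$ associates a space of conformal
blocks $\VV(X)$. Using Ocneanu rigidity and the non-Abelian Hodge correspondence, Godfard
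\cite{God} proved that these spaces have Hodge decompositions
\[
 \VV(X)=\bigoplus_{p\in\Q}\VV^p(X)
\]
that are compatible with degenerations of $X$ and unique up to shifts of $p$. He organized
the dimensions of the $\VV^p(X)$ into a Frobenius algebra. In Section~\ref{sechodge}, we fix
the shifts canonically and let the automorphisms of $X$ act on each $\VV^p(X)$.

When $\sum_ix_i=0$, the manifold $M$ is the mapping torus of the generator $f$ of the deck
group of a branched $\Z/n$-cover $X\to B$, with $B$ of genus $h$. The preimages of the $i$-th
special point of $B$ are colored by $\lambda_i$. We set
\begin{equation}\label{defZ}
 Z(X,f;t)=\sum_pe^{tp/n}\,\tr\big(f\mid\VV^p(X)\big).
\end{equation}

\subsection{Existence and uniqueness}

\begin{theorem*}[Fibering operators, (\ref{main})]
Let $\Cat$ be a modular fusion category. There is a unique family of unitary matrices
$W_x(t)$, $x\in\Q$, continuous in $t\in\R$, such that no entry $S_{0e}(t)$ of $S(t)=W_0(t)$
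vanishes and:
\begin{enumerate}
 \item $W_x(0)=W_x$, and $W_x(t)^{-1}W_{x+1}(t)$ does not depend on $t$;
 \item whenever $\sum_ix_i=0$ and $2h-2+r>0$, the sum
 \begin{equation}\label{deformed}
  \tau_t(M)=\sum_{e\in\Lambda}S_{0e}(t)^{2-2h-r}\prod_{i=1}^rW_{x_i}(t)(\lambda_i,e)
 \end{equation}
 equals $Z(X,f;t)$, up to a phase independent of $t$ and of the colors.
\end{enumerate}
The matrices $W_x(t)$ are real analytic in $t$. Moreover, $S(t)$ is constant if and only if
all the mapping class group representations of $\Cat$ are unitarizable.
\end{theorem*}

Formula \eqref{deformed} makes sense in any Euler number, and it deforms \eqref{RT}. As the
theorem applies to every automorphism, it describes the character of any finite group of
automorphisms of $X$ on each Hodge summand.

The case $f=\mathrm{id}$ is a diagonalized form of Godfard's formula for Hodge numbers. The
case $t=0$ is \eqref{RT}. It is closely related to the formulas of Bantay \cite{Ban} and of
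Ng and Schauenburg \cite{NS} for Frobenius--Schur indicators. We know of no earlier result
when $f\neq\mathrm{id}$ and $t\neq0$.

We do not construct a field theory from $\Cat$, and we do not compare our operators with those
of \cite{CKW} for specific gauge theories. In non-zero Euler number one should not expect
them to agree: there the operator that shifts the Euler number depends on the mass, while
ours is constant by (1).

\subsection{Signatures and Toledo invariants}

The conformal blocks of a Hermitian modular functor split as $\VV^+\oplus\VV^-$. Deroin and
March\'e \cite{DM} showed that the signatures are computed by a Frobenius algebra. The
equivariant signature of $f$ is
\[
 \Sign(f)=\tr(f\mid\VV^+)-\tr(f\mid\VV^-).
\]
When the Hermitian form polarizes a Hodge structure, this is a value of \eqref{defZ} at an
imaginary $t$. We obtain an analog of the $G$-signature theorem (Theorem~\ref{signature}).
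For automorphisms of even order, it involves the ordinary Verlinde algebra instead of the
algebra of signatures. For involutions it is completely explicit.

\begin{corollary*}[Involutions, (\ref{involutions})]
In the setting of Section~\ref{secsign}, let $f$ be an involution of an unmarked curve of
genus at least $2$, with $2k$ fixed points and quotient of genus $h$. Then
\[
 \Sign(f)=\sum_{e\in\Lambda}S_{0e}^{\,2-2h}
 \Big(\sum_{\lambda=\lambda^\dagger}\nu(\lambda)s(\lambda)\frac{S_{\lambda e}}{S_{0e}}\Big)^k.
\]
Here $\nu(\lambda)$ is the Frobenius--Schur indicator, and $s(\lambda)$ is the sign of the
Hermitian form for the sphere with two points colored $\lambda$.
\end{corollary*}

The classes $\ch\VV^+-\ch\VV^-$ are the higher Toledo invariants. They form a cohomological
field theory (CohFT) \cite{DM}, and so do the classes $\sum_pe^{tp}\ch\VV^p$ \cite{God}. By
Teleman's theorem \cite{Tel}, a semisimple CohFT is determined by its Frobenius algebra and a
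power series $R(z)$. Deroin and March\'e computed $R$ to first order for the
$\mathrm{SU}(2)$ and $\mathrm{SO}(3)$ theories. The next result reaches all orders, for all
modular functors.

\begin{theorem*}[The $R$-matrix, (\ref{congruence}) and (\ref{determination})]
Suppose that one of these CohFTs is semisimple and defined over a number field. For $\ell$
prime, expand the graded traces of an automorphism of order $\ell$ of the curve
$v^2=u^\ell+1$ in powers of $\log\zeta_\ell$. For each $k$ and all large $\ell$, these
expansions determine $R(z)$ modulo $(\ell,z^{k+1})$. Together they determine $R(z)$.
\end{theorem*}

This is not a closed formula. The coefficients of $R$ are recovered from their residues, as
in Ohtsuki's construction of a power series from the invariants of homology spheres
\cite{Oht}.

\subsection{Outline of the proof}

The trace of $f$ on $\VV^p(X)$ is constant in families, because its possible values form a
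finite set. Hence it can be computed on a nodal curve. This shows that the numbers
$Z(X,f;t)$ are the correlators of a commutative Frobenius algebra
\[
 A=\bigoplus_{x\in\Q/\Z}A_x,
\]
in which each $A_x$ has basis $\Lambda$ and $A_0$ is Godfard's algebra. Algebras graded by
monodromies in this way go back to Turaev \cite{TurH}. Deshpande and Mukhopadhyay \cite{DeM}
use them for twisted conformal blocks.

Next we cut a torus along two different curves. This shows that every $A_x$ has the character
of the regular $A_0$-module. If $A_0$ is semisimple, its characters therefore extend to $A$,
and the extensions are the local terms of the formula.

For semisimplicity and unitarity we use the uniqueness of Hodge structures. Complex
conjugation of curves, followed by duality, produces a second Hodge structure. After a shift,
it must agree with the first. For real $t$, this makes $A$ a union of finite dimensional
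commutative $C^*$-algebras. Its characters then move analytically with $t$ and never collide.

\subsection{The Yang--Lee category}

Let $\Cat$ be the Yang--Lee category, with $\Lambda=\{0,Y\}$. Its Hodge numbers are given in
the introduction of \cite{God}. In our normalization,
\[
 A_0=\C[Y]/(Y^2-yY-1),\qquad y=e^{-t/2}.
\]
In genus $3$, the Hodge summands of degrees $0,-1,-2$ have dimensions $8,6,1$. By
\eqref{invformula}, the graded trace of the hyperelliptic involution is the coefficient of
$1$ in $(1+Y)^4$, which is $8+4y+y^2$. So the involution has traces $8,4,1$ on the three
summands. The signature is $3$ and the equivariant signature is $5$.

\subsection{Organization of the paper}

Section~\ref{sechodge} recalls the results we use, normalizes the Hodge structure and defines
the action of automorphisms. Section~\ref{secalgebra} constructs the algebra $A$ and studies
its characters. The main theorem is proved in Section~\ref{secproof}.
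Sections~\ref{secsign} and~\ref{secR} treat signatures and the $R$-matrix.

\section{Hodge structures and automorphisms of curves}\label{sechodge}

\subsection{Modular functors}

We use the modular functor of $\Cat$ \cite{Tur,BK} in the geometric form of
\cite[Section~2]{God}. Choose $N\geq1$ such that the twists $\theta_\lambda$ and the
multiplicative central charge are $N$-th roots of unity. Let $\Mbar_{g,m}(N)$ be the $N$-th
root stack of $\Mbar_{g,m}$ along the branches of its boundary. Let $T_i$ be the tangent line
at the $i$-th marked point, and let $H$ be the $(-2)$-th power of the determinant of the Hodge
bundle of the curve. Denote by
\[
 \X_{g,m}\longrightarrow\Mbar_{g,m}(N)
\]
the $\mu_N^{m+1}$-gerbe of $N$-th roots of $T_1,\dots,T_m,H$.

For each $\ul\in\Lambda^m$, the modular functor gives a flat bundle $\V_g(\ul)$ on
$\X_{g,m}$. The $i$-th factor of $\mu_N^{m+1}$ acts on it through $\theta_{\lambda_i}$, and
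the last factor acts through the central charge. The space $\V_0(\lambda,\mu)$ is a line if
$\mu=\lambda^\dagger$ and is zero otherwise. Disconnected curves are assigned tensor
products. There are mutually compatible flat isomorphisms for permuting the marked points,
for forgetting a point colored $0$, and for gluing. The last one describes the pullback of
$\V$ under the map that joins two marked points into a node:
\begin{equation}\label{gluing}
 \V(\ul)\simeq\bigoplus_{\mu\in\Lambda}\V(\ul,\mu,\mu^\dagger)\otimes\V_0(\mu,\mu^\dagger)^\vee .
\end{equation}
Under this map, $H^{1/N}$ pulls back to $H^{1/N}$. The normal line of the boundary pulls back
to $T_+^{1/N}\otimes T_-^{1/N}$, where $T_\pm$ are the tangent lines to the two branches.

We also use duality under reversal of orientation \cite[Chapters~IV and~V]{Tur}, \cite{AP}.
The antiholomorphic involution $X\mapsto\overline X$ pulls $\V_g(\ul^\dagger)$ back to the
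dual of the flat bundle $\V_g(\ul)$. This duality is compatible with the isomorphisms above,
up to a non-zero scalar on each summand.

\subsection{The balanced Hodge structure}

\begin{definition}
A \emph{Hodge structure} on $\V$ is a family of smooth decompositions
$\V_g(\ul)=\bigoplus_{p\in\Q}\V_g^p(\ul)$ with the following properties. Each is a
polarizable complex variation of Hodge structure, with $\V^p$ of type $(p,-p)$. The
permutation, forgetful and gluing isomorphisms preserve degrees, and $\V_0(0,0)$ has degree
$0$.
\end{definition}

Given $\delta:\Lambda\to\Q$ with $\delta(0)=0$, the \emph{shift} by $\delta$ adds
$\sum_i\delta(\lambda_i)$ to all the degrees in $\V_g(\ul)$.

\begin{theorem}[Godfard \cite{God}]\label{godfard}
The modular functor $\V$ has a Hodge structure, and any two differ by a shift.
\end{theorem}

For a Hodge structure $F$, define another decomposition $F^*$ by
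\[
 \V^p_{F^*}(X;\ul)=\V_F^p(\overline X;\ul^\dagger)^\vee .
\]
We call $F$ \emph{balanced} if $F^*=F$ and every line $\V_0(\lambda,\lambda^\dagger)$ has
degree $0$.

\begin{proposition}\label{balanced}
There is a unique balanced Hodge structure.
\end{proposition}

\begin{proof}
The dual of a variation of Hodge structure is again one, once $p$ is replaced by $-p$. The
same is true of the pullback by an antiholomorphic map, which exchanges the $(1,0)$ and
$(0,1)$ parts of the connection. The two sign changes cancel, so $F^*$ consists of
polarizable variations of Hodge structure. The structure isomorphisms preserve its degrees,
since this condition is not affected by rescaling summands. Thus $F^*$ is a Hodge structure.

Start with any $F$. Shifting by minus half the degree of $\V_0(\lambda,\lambda^\dagger)$, we
may assume that these lines have degree $0$. They then have degree $0$ for $F^*$ too. By
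Theorem~\ref{godfard}, $F^*$ is the shift of $F$ by some $\delta$, and
$\delta(\lambda^\dagger)=-\delta(\lambda)$.

The shifts $\varepsilon$ that keep these lines in degree $0$ are those with
$\varepsilon(\lambda^\dagger)=-\varepsilon(\lambda)$. Shifting $F$ by such an $\varepsilon$
shifts $F^*$ by $-\varepsilon$. So $\varepsilon=\delta/2$ gives a balanced structure. If two
balanced structures differ by $\varepsilon$, then the shift by $2\varepsilon$ changes no
degree. Hence neither does the shift by $\varepsilon$.
\end{proof}

From now on, $\V$ carries its balanced Hodge structure.

\subsection{The action of automorphisms}

Choose integers $a_\lambda$ and $b$, with $a_0=0$ and $a_{\lambda^\dagger}=a_\lambda$, such
that $\mu_N^{m+1}$ acts trivially on
\[
 \VV_g(\ul)=\V_g(\ul)\otimes\bigotimes_i\big(T_i^{1/N}\big)^{-a_{\lambda_i}}\otimes\big(H^{1/N}\big)^{-b}.
\]
This is a choice of conformal weights and of an additive central charge. We fix it
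throughout. The bundle $\VV_g(\ul)$ and its summands $\VV^p_g(\ul)$ descend to
$\Mbar_{g,m}(N)$. So a smooth stable colored curve $X$ has a graded vector space
$\VV(X)=\bigoplus_p\VV^p(X)$. Automorphisms of $X$ act on it, and they may permute marked
points of the same color. For disconnected $X$ they may also permute components.

\section{The algebra of cyclic covers}\label{secalgebra}

In this section $t$ is a fixed complex number.

\subsection{Graded traces}

Let $B$ be a smooth connected curve of genus $h$ with points $y_1,\dots,y_r$ colored by
$\lambda_1,\dots,\lambda_r$. Assume $2h-2+r>0$, and let
\[
 \varphi\in H^1\big(B\smallsetminus\{y_1,\dots,y_r\};\Q/\Z\big).
\]
Denote by $x_i$ its value on a small loop around $y_i$, so that $\sum_ix_i=0$ in $\Q/\Z$. If
$\varphi$ takes values in $\frac1n\Z/\Z$, it defines a branched $\Z/n$-cover $X\to B$, possibly
disconnected. Let $f$ be the deck transformation corresponding to $\frac1n$. Mark all the
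preimages of $y_i$ and color them by $\lambda_i$. Then $Z(X,f;t)$ is defined by \eqref{defZ}.

\begin{lemma}\label{constant}
The number $Z(X,f;t)$ depends neither on the complex structure of $B$ nor on $n$.
\end{lemma}

\begin{proof}
The Teichm\"uller space of $(B,y_1,\dots,y_r)$ is connected. On it, the trace of $f$ on
$\VV^p$ is continuous and takes finitely many values, so it is constant.

Suppose that $X$ has $d$ components, and let $X'$ be one of them. Then $(X',f^d)$ is the cover
attached to $\varphi$ and $n/d$, which is the smallest possible choice of $n$. The map $f$
permutes cyclically the $d$ tensor factors of $\VV(X)$. Only tensors whose $d$ factors have
the same degree contribute to its trace, so
\[
 \sum_pe^{tp/n}\tr\big(f\mid\VV^p(X)\big)=\sum_pe^{tdp/n}\tr\big(f^d\mid\VV^p(X')\big).\qedhere
\]
\end{proof}

We denote this number by $Z(B,\varphi;\ul)$, and extend it multiplicatively to disconnected
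$B$.

\begin{proposition}[Cutting]\label{cutting}
Let $\gamma$ be an essential non-peripheral simple closed curve on
$B\smallsetminus\{y_1,\dots,y_r\}$. Let $B'$ be the normalization of the curve obtained by
pinching $\gamma$, with its two new marked points. Let $\varphi'$ be the restriction of
$\varphi$. Then
\[
 Z(B,\varphi;\ul)=\sum_{\mu\in\Lambda}Z(B',\varphi';\ul,\mu,\mu^\dagger).
\]
\end{proposition}

\begin{proof}
Pinch $\gamma$ in a family over a disk. After a ramified base change, the covers form a family
of stable curves $X_s$, and its components define maps from the disk to the root stacks
$\Mbar_{g,m}(N)$. These stacks are separated and Deligne--Mumford, so $f$ extends over
$s=0$. As in Lemma~\ref{constant}, its trace on $\VV^p$ can be computed at $s=0$.

The normalization of $X_0$ is the cover $X'$ of $B'$ defined by $\varphi'$. The nodes of $X_0$
form a single orbit of $f$. Each node has one branch over each side of $\gamma$, and $f$
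preserves the sides. By \eqref{gluing} and the definition of $\VV$, the fiber at $s=0$ is
\[
 \bigoplus_{(\mu_\nu)}\VV\big(X';\ul,(\mu_\nu,\mu_\nu^\dagger)_\nu\big)\otimes
 \bigotimes_\nu\Big(\V_0(\mu_\nu,\mu_\nu^\dagger)^\vee\otimes L_\nu^{a_{\mu_\nu}}\Big).
\]
Here $\nu$ runs over the nodes, and $L_\nu=T_+^{1/N}\otimes T_-^{1/N}$ is the corresponding
normal line to the boundary. This identification is equivariant and preserves degrees.

The map $f$ permutes the summands, and it fixes only those for which all the $\mu_\nu$ equal
one color $\mu$. Consider such a summand. The lines $\V_0(\mu,\mu^\dagger)^\vee$ are copies
of one line of degree $0$, and $f$ permutes them. So it acts trivially on their tensor
product. The leading term of the family at $s=0$ gives a non-zero vector in each $L_\nu$.
Since $f$ is an automorphism of the whole family, it permutes these vectors. So it acts
trivially on $\bigotimes_\nu L_\nu$. The contribution of the summand is therefore
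$Z(B',\varphi';\ul,\mu,\mu^\dagger)$.
\end{proof}

\begin{corollary}\label{local}
The number $Z(B,\varphi;\ul)$ depends only on $h$ and on the pairs $(x_i,\lambda_i)$.
\end{corollary}

\begin{proof}
If $h=0$, the $x_i$ determine $\varphi$. If $h>0$, choose a one-holed torus in
$B\smallsetminus\{y_1,\dots,y_r\}$. The image of its first homology under $\varphi$ is a
finite cyclic group, so the kernel contains a primitive class. This class is represented by a
non-separating simple closed curve $\gamma$ with $\varphi(\gamma)=0$. Cut along $\gamma$ and
use induction on $h$.
\end{proof}

\subsection{The Frobenius algebra}

For $x\in\Q/\Z$, let $A_x$ be the vector space with basis $[x,\lambda]$, $\lambda\in\Lambda$.
Set $A=\bigoplus_xA_x$. By Corollary~\ref{local}, the graded traces define symmetric
multilinear forms on $A$:
\[
 Z_h\big([x_1,\lambda_1],\dots,[x_r,\lambda_r]\big)=Z(B,\varphi;\ul).
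\]
We give them the value $0$ when $\sum_ix_i\neq0$. Let $\eta$ be the bilinear form for which
the basis dual to $([x,\lambda])$ is $([-x,\lambda^\dagger])$. Define a commutative graded
product and a linear form on $A$ by
\[
 \eta(ab,c)=Z_0(a,b,c),\qquad\epsilon(a)=\eta(a,[0,0]).
\]
Finally, set $\Omega=\sum_\mu[0,\mu][0,\mu^\dagger]$. We write $A(t)$ when the value of $t$
matters.

\begin{proposition}\label{frobenius}
The algebra $A$ is associative, with unit $[0,0]$. Moreover:
\begin{enumerate}
 \item $Z_h(a_1,\dots,a_r)=\epsilon(\Omega^ha_1\cdots a_r)$ whenever $2h-2+r>0$;
 \item for $a\in A_0$, multiplication by $a$ on $A_x$ has trace $\epsilon(\Omega a)$, for
 every $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{cutting}, $\eta(ab,cd)=Z_0(a,b,c,d)$. This is symmetric in its four
arguments, which gives associativity.

To compute $Z_0([0,0],[x,\lambda],[-x,\mu])$, take $n$ to be the order of $x$. Then $f$ is a
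rotation of $\mathbb P^1$. After forgetting the points colored $0$, only the two poles are
marked, with colors $\lambda$ and $\mu$. The space is zero unless $\mu=\lambda^\dagger$. In
that case it is a line of degree $0$. The rotation is connected to the identity through
rotations, which turn the tangent lines at the two poles by opposite angles. Since
$a_\lambda=a_{\lambda^\dagger}$, it acts trivially. So $Z_0([0,0],a,b)=\eta(a,b)$. Hence
$[0,0]$ is the unit and $\eta(a,b)=\epsilon(ab)$.

For (1), cut along $h$ non-separating curves on which $\varphi$ vanishes, as in
Corollary~\ref{local}. Then cut the resulting sphere into pairs of pants.

For (2), consider a torus with one marked point. Choose a non-separating curve $\gamma$ and a
class $\varphi$ with $\varphi(\gamma)=x$. Cutting along $\gamma$ gives
\[
 Z_1(a)=\sum_\mu\eta\big(a[x,\mu],[-x,\mu^\dagger]\big)=\tr(a\mid A_x).
\]
The left-hand side equals $\epsilon(\Omega a)$ by (1).
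\end{proof}

The subalgebra $A_0$ is a specialization of the Frobenius algebra of Hodge numbers of
\cite{God}. At $t=0$ it is the Verlinde algebra.

\subsection{Characters}

\begin{theorem}[Fixed point formula]\label{fixedpoint}
Assume that $A_0$ is semisimple. For each primitive idempotent $e$ of $A_0$, there is an
algebra homomorphism $\chi_e:A\to\C$ with $\chi_e(e)=1$. For any choice of these
homomorphisms, and whenever $\sum_ix_i=0$,
\begin{equation}\label{fp}
 \epsilon\Big(\Omega^h\prod_i[x_i,\lambda_i]\Big)
 =\sum_e\epsilon(e)^{1-h}\prod_i\chi_e\big([x_i,\lambda_i]\big).
\end{equation}
\end{theorem}

\begin{proof}
By Proposition~\ref{frobenius}(2),
\[
 \dim eA_x=\epsilon(\Omega e)=\dim eA_0=1 .
\]
The form $\eta$ pairs $eA_x$ and $eA_{-x}$ perfectly. So every non-zero element of $eA_x$ is
invertible in the algebra $eA$. These elements form an Abelian group, which is an extension
of $\Q/\Z$ by $\C^\times$. The extension splits because $\C^\times$ is divisible. Hence $eA$
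is isomorphic to the group algebra of $\Q/\Z$, and its augmentation gives $\chi_e$.

From $\epsilon(\Omega e)=1$ we get $\chi_e(\Omega)=\epsilon(e)^{-1}$. Now apply the identity
$\epsilon(a)=\sum_e\epsilon(e)\chi_e(a)$, valid for $a\in A_0$.
\end{proof}

Let $*$ be the antilinear involution of $A$ given by $[x,\lambda]^*=[-x,\lambda^\dagger]$.
For $n\geq1$, let $A^{(n)}$ be the sum of the $A_x$ with $nx=0$.

\begin{proposition}[Positivity]\label{positivity}
If $t$ is real, each $A^{(n)}$ is a commutative $C^*$-algebra for the involution $*$. In
particular it is semisimple, and its characters satisfy $\chi(a^*)=\overline{\chi(a)}$.
Moreover $\epsilon(e)>0$ for each primitive idempotent $e$ of $A_0$.
\end{proposition}

\begin{proof}
As the Hodge structure is balanced, $\V^p(\overline X;\ul^\dagger)$ is dual to
$\V^p(X;\ul)$. The lines $T_i^{1/N}$ and $H^{1/N}$ of $\overline X$ are conjugate to those of
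$X$. For a finite group, conjugate representations are dual. Hence
\[
 \tr\big(f\mid\VV^p(\overline X;\ul^\dagger)\big)=\overline{\tr\big(f\mid\VV^p(X;\ul)\big)}.
\]
The orientation of $\overline B$ is opposite to that of $B$, so the cover
$\overline X\to\overline B$ has local monodromies $-x_i$. For real $t$, it follows that
\[
 Z_0(a^*,b^*,c^*)=\overline{Z_0(a,b,c)},
\]
which means that $(ab)^*=a^*b^*$.

The Hermitian form $\langle a,b\rangle=\epsilon(a^*b)$ is positive definite, since the basis
$([x,\lambda])$ is orthonormal. For this form, the adjoint of multiplication by $a$ is
multiplication by $a^*$. So the regular representation of $A^{(n)}$ is a faithful
$*$-representation on a Hilbert space. Finally, $e^*=e$ and
$\epsilon(e)=\langle e,e\rangle>0$.
\end{proof}

\section{Existence and uniqueness of fibering operators}\label{secproof}

\subsection{The undeformed matrices}\label{subRT}

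We make \eqref{RT} precise. The Reshetikhin--Turaev space of a torus has a basis $(v_\lambda)$,
given by the trivial filling with core colored $\lambda$. Define linear forms $\phi_e$ by
$\phi_e(v_\lambda)=S_{\lambda e}$. By the Verlinde formula, the product of a circle with a
surface of genus $h$ with $r$ boundary components has invariant
$\sum_eS_{0e}^{2-2h-r}\phi_e^{\otimes r}$.

For $x\in\Q$, choose a gluing map of slope $x$. Let $W_x(\lambda,e)$ be the value of $\phi_e$
on the resulting solid torus, with core colored $\lambda$. This gives \eqref{RT}. The matrix
$W_x$ is unitary, because $S$ and the diagonal matrix of twists are. We take $W_0=S$, and we
choose the gluing maps for $x$ and $x+1$ to differ by a Dehn twist along the fiber. Then
$W_x^{-1}W_{x+1}$ is diagonal.

Suppose that $\sum_ix_i=0$. With a suitable sign convention for slopes, $M$ is the mapping
torus of $f$ on a cover $X\to B$ with local monodromies $x_i$ modulo $1$. The invariant of a
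mapping torus is a trace \cite{Tur}. So $\tau(M)$ equals $Z(X,f;0)$ up to two kinds of phases.
One comes from the anomaly and does not depend on the colors. The others compare the framing
of each core with the rational framing given by the nearby fibers. Each of these depends only
on the filling and on its color, and we absorb it in the rows of $W_x$. With this convention,
\begin{equation}\label{atzero}
 \sum_eS_{0e}^{\,2-2h-r}\prod_iW_{x_i}(\lambda_i,e)=c\cdot Z(X,f;0),
\end{equation}
where $|c|=1$ and $c$ is independent of the colors.

\subsection{Proof of the main theorem}

\begin{theorem}\label{main}
There is a unique family of unitary matrices $W_x(t)$, $x\in\Q$, continuous in $t\in\R$, such
that no entry $S_{0e}(t)$ of $S(t)=W_0(t)$ vanishes and:
\begin{enumerate}
 \item $W_x(0)=W_x$, and $W_x(t)^{-1}W_{x+1}(t)$ does not depend on $t$;
 \item if $\sum_ix_i=0$ and $2h-2+r>0$, then $\tau_t(M)=c\cdot Z(X,f;t)$ for a phase $c$
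 independent of $t$ and of the colors.
\end{enumerate}
The $W_x(t)$ are real analytic. The matrix $S(t)$ is constant if and only if every
$\V_g(\ul)$ has a flat positive definite Hermitian form.
\end{theorem}

\begin{proof}[Proof of existence]
The structure constants of $A^{(n)}(t)$ are analytic in $t$, and by
Proposition~\ref{positivity} the algebra is semisimple for all real $t$. So its characters
form an analytic covering of $\R$, which is trivial. Each character of $A(0)$ therefore
extends uniquely to an analytic family of characters of the $A(t)$.

For $e\in\Lambda$, the Verlinde algebra has the character
$[0,\lambda]\mapsto S_{\lambda e}/S_{0e}$. Extend it to $A(0)$ by Theorem~\ref{fixedpoint},
and let $\chi_e^t$ be the resulting family. Let $\pi_e(t)\in A_0(t)$ be the corresponding
idempotent. The function $\epsilon(\pi_e(t))$ is positive, and it equals $S_{0e}^2$ at $t=0$.
Let $S_{0e}(t)$ be its real analytic square root with value $S_{0e}$ at $0$. Set
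\[
 U_x(t)(\lambda,e)=S_{0e}(t)\,\chi_e^t\big([x,\lambda]\big).
\]
This matrix is unitary, because
\[
 \sum_e\overline{U_x(t)(\lambda,e)}\,U_x(t)(\mu,e)=\epsilon\big([x,\lambda]^*[x,\mu]\big)=\delta_{\lambda\mu}.
\]
By Proposition~\ref{frobenius} and \eqref{fp},
\begin{equation}\label{withU}
 Z(X,f;t)=\sum_eS_{0e}(t)^{2-2h-r}\prod_iU_{x_i}(t)(\lambda_i,e).
\end{equation}

It remains to compare $U_x(0)$ with $W_x$. We have $U_0(0)=S=W_0$. Apply \eqref{atzero} and
\eqref{withU} with $h=0$ and slopes $(x,-x,0)$. The columns of $S$ are linearly independent.
So for each $e$,
\[
 W_x(\cdot,e)\otimes W_{-x}(\cdot,e)=c\cdot U_x(0)(\cdot,e)\otimes U_{-x}(0)(\cdot,e).
\]
Hence $W_x=U_x(0)D_x$ for a diagonal unitary matrix $D_x$, with $D_0=1$.

Now take any slopes with $\sum_ix_i=0$ and $r\geq1$. The tensors
$\bigotimes_iU_{x_i}(0)(\cdot,e)$, for $e\in\Lambda$, are linearly independent. Comparing
\eqref{atzero} and \eqref{withU} again, we find $\prod_iD_{x_i}(e,e)=c$ for every $e$. So the
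matrices
\[
 W_x(t)=U_x(t)D_x
\]
satisfy (2), the case $r=0$ being \eqref{withU} itself. They satisfy (1) because
$U_{x+1}(t)=U_x(t)$.
\end{proof}

\begin{proof}[Proof of uniqueness]
Let $W'_x(t)$ be another family, and let $S'(t)=W'_0(t)$. The phases $c$ are the same for both
families, since they are determined at $t=0$. They equal $1$ when all the slopes are $0$.

Apply (2) with $h=0$ and slopes $(0,0,0)$. Taking one color to be $0$ gives $S'S'^{\,T}=C$,
where $C$ is the matrix of the involution $\dagger$. Thus $S'^{\,T}CS'=1$. With three
arbitrary colors, it follows that
\[
 \sum_\nu Z_0\big([0,\lambda],[0,\mu],[0,\nu^\dagger]\big)\,S'_{\nu e}
 =\frac{S'_{\lambda e}S'_{\mu e}}{S'_{0e}}.
\]
So $[0,\lambda]\mapsto S'_{\lambda e}(t)/S'_{0e}(t)$ is a character of $A_0(t)$. By continuity
it is $\chi_e^t$. The relation $S'^{\,T}CS'=1$ then determines $S'_{0e}(t)^2$, and continuity
gives $S'(t)=S(t)$.

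Using the slopes $(x,-x,0)$ as above, we get
\[
 W'_x(t)(\cdot,e)=d_e(x,t)\,W_x(t)(\cdot,e)
\]
for scalars $d_e(x,t)$, with $d_e(0,t)=1$. Using three slopes with sum $0$, we see that
$x\mapsto d_e(x,t)$ is a homomorphism from $\Q$ to $\C^\times$. By (1), it is trivial on $\Z$.
So $d_e(x,t)$ is a root of unity whose order divides the denominator of $x$. It is continuous
in $t$ and equals $1$ at $t=0$. Hence it equals $1$.
\end{proof}

\begin{proof}[Proof of the last assertion]
If $S(t)$ is constant, so is
\[
 \sum_pe^{tp}\dim\V^p_0(\lambda,\mu,\nu).
\]
So all the spaces $\V_0(\lambda,\mu,\nu)$ have degree $0$. By \eqref{gluing}, every
$\V_g(\ul)$ has degree $0$, and a polarization is then a flat definite form.

Conversely, suppose that flat positive definite forms exist. Placing everything in degree $0$
then defines a balanced Hodge structure. It is the only one by Proposition~\ref{balanced}, so
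$A(t)$ does not depend on $t$.
\end{proof}

\subsection{Graded Frobenius--Schur indicators}

Let $f$ be a rotation of order $n$ of the sphere, with one free orbit colored by $\lambda$.
At $t=0$, its trace is a higher Frobenius--Schur indicator of $\lambda$. The dimension of the
space is in general exponential in $n$. Unitarity gives a bound that is independent of $n$.

\begin{corollary}
For real $t$, the number $Z(X,f;t)$ lies in the convex hull of the eigenvalues of
$[0,\lambda]$ acting on $A_0(t)$.
\end{corollary}

\begin{proof}
For some $x$ of order $n$, it equals
\[
 \epsilon\big([x,0]^*[x,0][0,\lambda]\big)=\sum_e|W_x(t)(0,e)|^2\,\chi_e^t([0,\lambda]).\qedhere
\]
\end{proof}

When $n=2$, the space is $\V_0(\lambda,\lambda)$. It vanishes unless
$\lambda=\lambda^\dagger$. In that case it is a line of degree $0$, and $f$ acts on it by a
sign $\nu(\lambda)$, the Frobenius--Schur indicator. Therefore
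\[
 [\tfrac12,0]^2=K,\qquad\text{where}\quad K=\sum_{\lambda=\lambda^\dagger}\nu(\lambda)[0,\lambda].
\]
Let $f$ be an involution of an unmarked curve of genus at least $2$, with $2k$ fixed points
and quotient of genus $h$. Coloring the fixed points by $0$, we get from
Proposition~\ref{frobenius} that
\begin{equation}\label{invformula}
 \sum_pe^{tp/2}\tr\big(f\mid\VV^p(X)\big)=\epsilon(\Omega^hK^k).
\end{equation}

\section{Equivariant signatures}\label{secsign}

In this section we assume that $\V$ is Hermitian. We also assume that its Hermitian form
polarizes a Hodge structure with integer degrees, with sign $(-1)^q$ in degree $q$.
Polarizations of this kind are considered in \cite[Section~3]{God}. By
Theorem~\ref{godfard}, we have
\[
 q=p+\sum_i\delta(\lambda_i)
\]
for some shift $\delta$, where $p$ is the balanced degree. The \emph{signature algebra}
\cite{DM} is the Frobenius algebra with basis $\Lambda$ whose two-point and three-point
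functions are the signatures of the spaces $\V_0(\lambda,\mu)$ and $\V_0(\lambda,\mu,\nu)$.

\begin{theorem}[$G$-signature formula]\label{signature}
Let $n\geq1$. If $n$ is even, let $V$ be the Verlinde algebra. If $n$ is odd, let $V$ be the
signature algebra, and assume that it is semisimple. There are numbers $G_e(x,\lambda)$,
indexed by the primitive idempotents $e$ of $V$, by $x\in\frac1n\Z/\Z$ and by
$\lambda\in\Lambda$, with the following property. For every colored $\Z/n$-cover $X\to B$ as
in Section~\ref{secalgebra},
\[
 \Sign(f)=\sum_e\epsilon(e)^{1-h}\prod_{i=1}^rG_e(x_i,\lambda_i).
\]
\end{theorem}

\begin{proof}
Take $t=i\pi n$. For $m=2$ or $3$,
\[
 \epsilon\big([0,\lambda_1]\cdots[0,\lambda_m]\big)
 =\prod_je^{-i\pi n\delta(\lambda_j)}\cdot\sum_q(-1)^{nq}\dim\V_0^{(q)}(\lambda_1,\dots,\lambda_m),
\]
where $\V^{(q)}$ is the summand of integer degree $q$. The last sum is the dimension if $n$ is
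even, and the signature if $n$ is odd. So the map
\begin{equation}\label{iso}
 A_0(i\pi n)\longrightarrow V,\qquad[0,\lambda]\longmapsto e^{-i\pi n\delta(\lambda)}\lambda,
\end{equation}
is an isomorphism of Frobenius algebras. In particular, Theorem~\ref{fixedpoint} applies.

Let $d(x)$ be $n$ divided by the order of $x$. This is the number of preimages of a point with
monodromy $x$. Since $(-1)^q=e^{i\pi p}\prod_je^{i\pi d(x_j)\delta(\lambda_j)}$ on $\VV(X)$, we
have
\[
 \Sign(f)=Z(X,f;i\pi n)\prod_je^{i\pi d(x_j)\delta(\lambda_j)}.
\]
So we may take $G_e(x,\lambda)=e^{i\pi d(x)\delta(\lambda)}\chi_e([x,\lambda])$.
\end{proof}

\begin{corollary}\label{involutions}
Let $f$ be an involution of an unmarked curve of genus at least $2$, with $2k$ fixed points
and quotient of genus $h$. Let $s(\lambda)$ be the sign of the Hermitian form on
$\V_0(\lambda,\lambda)$. Then
\[
 \Sign(f)=\sum_{e\in\Lambda}S_{0e}^{\,2-2h}
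 \Big(\sum_{\lambda=\lambda^\dagger}\nu(\lambda)s(\lambda)\frac{S_{\lambda e}}{S_{0e}}\Big)^k.
\]
\end{corollary}

\begin{proof}
The signature is the value of \eqref{invformula} at $t=2i\pi$. If $\lambda=\lambda^\dagger$,
the line $\V_0(\lambda,\lambda)$ has integer degree $2\delta(\lambda)$, so
$e^{-2i\pi\delta(\lambda)}=s(\lambda)$. Hence \eqref{iso} sends $K$ to
$\sum_\lambda\nu(\lambda)s(\lambda)\lambda$. Now diagonalize the Verlinde algebra.
\end{proof}

\section{The \texorpdfstring{$R$}{R}-matrix}\label{secR}

\subsection{Setting}

We work in one of two situations. In the first, $\V=\bigoplus_p\V^p$ is the balanced Hodge
structure, and $t$ is such that the numbers $e^{tp}$ are algebraic. In the second, $\V$ is any
Hermitian modular functor, $\V^0=\V^+$, $\V^1=\V^-$ and $t=i\pi$. In both cases, the classes
\[
 \omega_{g,m}(\lambda_1,\dots,\lambda_m)=\sum_pe^{tp}\ch\V^p_g(\ul)
\]
form a CohFT with unit over a number field $F$, by \cite[Section~3]{God} and \cite{DM}
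respectively. Denote its Frobenius algebra by $(V,\epsilon)$ and its handle element by
$\Omega$. We assume that $V$ is semisimple, and we enlarge $F$ so that $V$ splits. In the
first situation, semisimplicity holds for all real $t$ by Proposition~\ref{positivity}.

By Teleman's theorem \cite{Tel}, there is a unique series
$R(z)\in\mathrm{id}+z\,\mathrm{End}(V)[[z]]$ whose Givental action sends the degree $0$ part
of $\omega$ to $\omega$. By uniqueness, $R$ is defined over $F$. We follow the conventions of
\cite{PPZ}, and we only need the following consequence. On the open part $\M_{g,m}$,
\begin{equation}\label{teleman}
 \omega_{g,m}(\lambda_1,\dots,\lambda_m)
 =\epsilon\Big(\Omega^g\exp\Big(\sum_{j\geq1}c_j\kappa_j\Big)\prod_iR^{-1}(\psi_i)\lambda_i\Big).
\end{equation}
Here the $c_j\in V$ depend only on $R$, and $\psi_i$ is the first Chern class of the $i$-th
cotangent line. The class $\kappa_j$ is the integral of $c_1(\omega_{\log})^{j+1}$ along the
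fibers of the universal curve, where $\omega_{\log}$ is the canonical bundle twisted by the
marked points.

Let $\ell$ be a prime that does not divide $N$, and let $\zeta=e^{2i\pi/\ell}$. Let $f$ be an
automorphism of order $\ell$ of a smooth curve that fixes every marked point. It has a unique
lift $\hat f$ of order $\ell$ to the gerbe $\X_{g,m}$. The traces of $\hat f$ on the $\V^p$
differ from those of $f$ on the $\VV^p$ by a single power of $\zeta$. For $k\leq\ell-2$,
there is a ring homomorphism
\[
 \iota:\Z[\zeta]\longrightarrow\mathbb F_\ell[z]/z^{k+1},\qquad\zeta\longmapsto e^z,
\]
because $\Z[\zeta]/\ell=\mathbb F_\ell[\zeta]/(\zeta-1)^{\ell-1}$.

\subsection{Congruences}

The proof of the next theorem evaluates tautological classes on a cyclic subgroup of the
mapping class group, an idea that appears in \cite{KU}.

\begin{theorem}\label{congruence}
Fix $k,m\geq1$. The following holds for every sufficiently large prime $\ell$. Let $f$ be an
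automorphism of order $\ell$ of a smooth connected curve $X$ of genus $g\geq2$, with exactly
$m$ fixed points. Color them by $\lambda_1,\dots,\lambda_m$, and suppose that $f$ acts on the
$i$-th cotangent line by $\zeta^{w_i}$. Then
\[
 \sum_pe^{tp}\,\iota\big(\tr(\hat f\mid\V^p(X))\big)\equiv
 \epsilon\Big(\Omega^g\prod_{i=1}^mR^{-1}(w_iz)\lambda_i\Big)\pmod{\ell,\ z^{k+1}}.
\]
\end{theorem}

\begin{proof}
Let $\mathcal O=\mathcal O_F\otimes\Z_{(\ell)}$. Take $\ell>k+1$ prime to $N$. Also take it so
large that the following lie in $\mathcal O$:
\begin{itemize}
 \item the structure constants of $V$, and the coefficients of $\epsilon$ and $\Omega$;
 \item the coefficients of $c_1,\dots,c_k$, and those of $R^{-1}$ up to order $k$;
 \item the numbers $e^{tp}$, for all degrees $p$ that occur in any genus.
\end{itemize}
The last condition excludes only finitely many primes, since by \eqref{gluing} the degrees lie
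in a finitely generated subgroup of $\Q$.

The gerbe $\X_{g,m}$ is banded by a group of order prime to $\ell$. So its open part has the
same cohomology with coefficients in $\mathcal O$ as the pure mapping class group
$\Gamma_{g,m}$. In degrees at most $2k$, both sides of \eqref{teleman} therefore define
classes in $H^*(\Gamma_{g,m};\mathcal O)$, and their difference is torsion.

By the Riemann--Hurwitz formula, $\ell\leq2g+1$. By Harer's stability theorem \cite{Har}, the
finitely generated groups $H^j(\Gamma_{g,m};\Z)$, $j\leq2k$, do not depend on $g$ once $g$ is
large. So they have no $\ell$-torsion when $\ell$ is large. Hence \eqref{teleman} holds in
$H^{\leq2k}(\Gamma_{g,m};\mathcal O)$.

We restrict this identity to the subgroup $G$ generated by $f$. Its cohomology is
$\mathcal O[z]/(\ell z)$, where $z$ is the first Chern class of the character
$f\mapsto\zeta$. The character $f\mapsto\zeta^a$ has Chern character $e^{az}$. So, modulo
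$\ell$, the left-hand side of \eqref{teleman} restricts to the left-hand side of the
congruence. The class $\psi_i$ restricts to $w_iz$.

Finally, all the ramification points of $X\to X/G$ are marked. So $\omega_{\log}$ is
equivariantly the pullback of the corresponding bundle on the curve $X/G$. Its equivariant
first Chern class is pulled back from $H^2(X/G;\Z)$, and hence has square zero. Thus
$\kappa_j$ restricts to $0$ for every $j\geq1$.
\end{proof}

\begin{corollary}\label{determination}
For $\ell\geq5$ prime, consider the curve $v^2=u^\ell+1$ with the group of automorphisms
$u\mapsto\zeta^au$, and color its three fixed points in all possible ways. For each $k$ and
all large $\ell$, the algebra $V$ and the graded traces of this group determine $R$ modulo
$(\ell,z^{k+1})$. Consequently, these traces for any infinite set of primes determine $R$ and
all the classes $\omega_{g,m}$ on $\Mbar_{g,m}$.
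\end{corollary}

\begin{proof}
The curve has genus $g=(\ell-1)/2$, and the fixed points are $(0,\pm1)$ and $\infty$. The
function $u$ is a local coordinate at the first two and has a double pole at the third. So
there is a generator $f$ with $(w_1,w_2,w_3)=(2,2,-1)$.

Write $R^{-1}=\sum_jQ_jz^j$, and $Q_je'=\sum_eQ_j(e,e')e$ in the basis of primitive
idempotents. For large $\ell$ this is a basis over $\mathcal O$, and each $\epsilon(e)$ is a
unit. By multilinearity, Theorem~\ref{congruence} gives the residue of
\[
 \epsilon\big(\Omega^g\cdot R^{-1}(2z)e'\cdot R^{-1}(2z)e\cdot R^{-1}(-z)e\big).
\]
For $1\leq j\leq k$, the coefficient of $z^j$ is a polynomial in the entries of
$Q_1,\dots,Q_{j-1}$, plus
\[
 \epsilon(e)^{1-g}\,Q_j(e,e')\cdot
 \begin{cases}2^j&\text{if }e\neq e',\\ 2^{j+1}+(-1)^j&\text{if }e=e'.\end{cases}
\]
Both constants are invertible modulo large $\ell$. So $Q_1,\dots,Q_k$ are determined modulo
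$\ell$, by induction on $j$. An element of $F$ is determined by its residues modulo infinitely
many primes, so the traces determine $R$. By Teleman's theorem, $V$ and $R$ determine
$\omega$.
\end{proof}

\end{document}
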